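# Double shuffle implies the pentagon for pro-$p$ groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ we prove that the pro-$p$ double shuffle group equals the pro-$p$ Grothendieck–Teichmüller group. The same holds for the pro-$p$ Kashiwara–Vergne group, up to a central factor $\mathbb Z_p$. These are the pro-$p$ forms of the conjectures $\mathrm{DMR}_0=\mathrm{GRT}_1$ and $\mathfrak{krv}_2=\mathbb Qt\oplus\mathfrak{grt}_1$. As a consequence, modulo $\zeta(2)$, the ideal of all motivic relations among multiple zeta values is the closure of the extended double shuffle ideal in a $p$-adic norm.

## 1. Introduction

Ihara, Kaneko and Zagier [IKZ] conjectured that the extended double shuffle relations give all relations among multiple zeta values. The algebraic part of this conjecture says that they give all *motivic* relations. It underlies the comparison of formal and motivic varieties in [BCKLP].

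### Previous results

There are inclusions of prounipotent groups
$$\mathrm{GRT}_1\subset \mathrm{DMR}_0\hookrightarrow \mathrm{KRV}$$
between the Grothendieck–Teichmüller group [Dr], the double shuffle group [R] and the Kashiwara–Vergne group [AT].

- The first inclusion is due to Furusho [F2]. The second is due to Schneps [S2], Enriquez–Furusho [EF2] and Kawamura (see [KM]).
- Kawamura and Maesaka [KM] showed that $\mathrm{KRV}$, without its central factor, is cut out by the double shuffle relations in which one stuffle factor has depth one.
- By Brown's theorem [B] and the recent proofs of the Deligne–Drinfeld conjecture [O, W, H], $\mathrm{GRT}_1$ is the motivic group.

It remains to reverse the inclusions, that is, to deduce the pentagon equation from the double shuffle or Kashiwara–Vergne equations. This has been checked by computer through weight 29 [NW]. Kuno [K] related the Kashiwara–Vergne equations to the pentagon in a first-order quotient. Enriquez and Furusho [EF1] computed the discrete double shuffle group. They also defined its pro-$p$ version and proved that it contains $\mathrm{GT}_p$.

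### New results

Fix any prime $p$. Let $G$ be the free pro-$p$ group on $a,c$. Setting $a=e^x$ and $c=e^y$ embeds $G$ in the group $G(\mathbb Q_p)$ of group-like elements of $\hat U=\mathbb Q_p\langle\!\langle x,y\rangle\!\rangle$.

The Betti forms $\mathrm{GT}(\mathbb Q_p)\subset\mathrm{DMR}^{\mathrm B}(\mathbb Q_p)$ of the first two groups consist of pairs $(\lambda,f)\in\mathbb Q_p^\times\times G(\mathbb Q_p)$. The groups $\mathrm{GT}_p\subset\mathrm{DMR}_p$ are their intersections with $\mathbb Z_p^\times\times G$ (see [EF1, §6]). Write $\mathrm{GT}_{p,1}$ for the subgroup with $\lambda=1$.

The Betti form $\mathrm{KV}(\mathbb Q_p)$ of the third group consists of automorphisms of $G(\mathbb Q_p)$. Its definition is recalled in §7. It contains the automorphism $\tau:g\mapsto(ac)^{-1}g(ac)$, and an automorphism $\alpha_f$ for each $f\in\mathrm{GT}_1(\mathbb Q_p)$ [AET]. Let $\mathrm{KV}_p$ be the stabilizer of $G$ in $\mathrm{KV}(\mathbb Q_p)$.

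**Theorem A.** *Every element of $\mathrm{KV}_p$ is uniquely of the form $\tau^n\alpha_f$ with $n\in\mathbb Z_p$ and $f\in\mathrm{GT}_{p,1}$. Thus $\mathrm{KV}_p\cong\mathbb Z_p\times\mathrm{GT}_{p,1}$.*

**Theorem B.** *We have $\mathrm{DMR}_p=\mathrm{GT}_p$. That is, every pro-$p$ solution of the double shuffle equations satisfies the duality, hexagon and pentagon equations.*

Let $\mathcal O$ be the $\mathbb Q$-algebra of regular functions on group-like series in $x,y$ without linear terms. This is the regularized shuffle algebra. It has three ideals
$$I_1\subset I_{\rm DS}\subset I_{\rm mot}.$$
Each is generated by $\zeta(2)$ together with, respectively, the depth-one relations of [KM], all extended double shuffle relations, and all motivic relations.

Fix a rational associator $\Phi$ with coupling constant $1$, and define automorphisms of $\hat U$ by
$$\mathrm{aut}_\phi(x)=\phi x\phi^{-1},\qquad \mathrm{aut}_\phi(y)=y .$$
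For $f\in[G,G]$ let $\phi_f$ be the group-like series without linear terms satisfying $\mathrm{aut}_{\phi_f}=\mathrm{aut}_\Phi\,\mathrm{aut}_f\,\mathrm{aut}_\Phi^{-1}$. Since $[G,G]$ is compact and Zariski dense among such series,
$$\|w\|_p=\sup_{f\in[G,G]}|w(\phi_f)|_p$$
is a norm on $\mathcal O$.

**Theorem C.** *For every $p$, the ideal $I_{\rm mot}$ is the closure of $I_{\rm DS}$, and also of $I_1$, for the norm $\|\cdot\|_p$.*

**What is not proved.** The prounipotent equality $I_{\rm DS}=I_{\rm mot}$ remains open. By Theorem C it is equivalent to $I_{\rm DS}$ being closed for a single prime. Our proof uses that certain distributions are bounded. In the prounipotent setting they could be derivatives of the Dirac mass at the identity, which our support arguments do not detect.

### Method

Following Alekseev and Torossian, we attach to $\theta\in\mathrm{KV}_p$ an automorphism $\Theta$ of a free group of rank three that satisfies a pentagon identity. We must show that $\Theta$ is a braid. The first obstruction is a measure $M$ on $G^m$ for some $m\ge2$.

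The pentagon identity produces a four-strand braid, which we read along two different strands. To leading order, the comparison shows that $M$ is supported on commuting tuples. To the next order, it shows that their entries are loops without self-intersection. In a pair of pants such loops are peripheral, and the lantern relation then forces $M=0$. The operations $\eta$ and $\mu$ below are forms of Turaev's intersection and self-intersection operations [T].

## 2. Preliminaries

Subgroups are closed and homomorphisms are continuous. In a free pro-$p$ group, the centralizer $C$ of a nontrivial element is procyclic, and it is the centralizer of each of its nontrivial elements.

### Measures and conjugators

For a profinite space $X$, let $\mathcal M(X)=\mathbb Z_p[[X]]$ be the module of $\mathbb Z_p$-valued measures. Maps act on measures by push-forward. Put $\Lambda=\mathbb Z_p[[G]]\subset\hat U$.

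**Lemma 1.** *Let $\mathbb Z_p$ act continuously on $X$, and freely on an invariant open subset $\Omega$. Then every invariant measure vanishes on $\Omega$.*

*Proof.* A compact open $V\subset\Omega$ is stable under an open subgroup $A\subset\mathbb Z_p$. The finite group $A/p^nA$ acts freely on $V/p^nA$, so it has a clopen fundamental domain. Hence the measure of $V$ is divisible by $p^n$ for every $n$. ∎

**Lemma 2.** *Let $w$ belong to a free basis of $G$, and let $h=\gamma w\gamma^{-1}$ with $\gamma\in G(\mathbb Q_p)$. The coset $\gamma w^{\mathbb Q_p}$ is a continuous function of $h$. If $h\in G$, this coset meets $G$.*

*Proof.* We may take $w=a$ and normalize $\gamma$ to have no linear term in $x$. On the free Lie algebra, over $\mathbb Q_p$ or $\mathbb F_p$, the kernel of $\operatorname{ad}x$ is spanned by $x$. So the equation $\log h=\gamma x\gamma^{-1}$ determines $\log\gamma$ degree by degree, by polynomial formulas.

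Suppose $h\in G$, and let $l$ be the leading term of $\log\gamma$. Then $[l,x]$ is the leading term of $\log(ha^{-1})$, so it is integral. Hence $l$ is integral and is the leading term of an element of $G$. Conjugate by that element and repeat. ∎

### Special automorphisms

Let $F_n$ be the free pro-$p$ group on $x_1,\dots,x_n$. Let $A_n$ be the group of automorphisms $\vartheta$ that fix $x_1\cdots x_n$ and satisfy $\vartheta(x_i)=u_i^{-1}x_iu_i$. We make $u_i=u_i(\vartheta)$ unique by requiring its exponent sum in $x_i$ to vanish. Then
$$u_i(\vartheta\vartheta')=u_i(\vartheta)\,\vartheta(u_i(\vartheta')).\tag{1}$$
Setting $x_i=1$ gives the deletion $\epsilon_i:A_n\to A_{n-1}$ and the longitude $\lambda_i(\vartheta)=u_i|_{x_i=1}$. By (1),
$$r_i=(\lambda_i,\epsilon_i):A_n\longrightarrow F_{n-1}\rtimes A_{n-1}$$
is a homomorphism.

We use the usual cabling homomorphisms. For example, for $\vartheta\in A_2$, the conjugators of $\vartheta^{12,3}$ are $(u_1,u_1,u_2)$ evaluated at $(x_1x_2,x_3)$. Those of $\vartheta^{1,2}$ are $(u_1,u_2,1)$. A cabled automorphism commutes with special automorphisms acting inside the cable, since these fix the product of the cabled generators.

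Let $P_n\subset A_n$ be the closure of the pure braid group, with $x_{i,i+1}=\tau^{i,i+1}$. For discrete pure braids, $\lambda_i$ identifies the kernel of $\epsilon_i$ with the free group of rank $n-1$, and cabling splits $\epsilon_i$. Thus $P_n\cap\ker\epsilon_i$ has $n-1$ generators and maps onto $F_{n-1}$. Therefore
$$\lambda_i:P_n\cap\ker\epsilon_i\xrightarrow{\ \sim\ }F_{n-1}.\tag{2}$$
By induction, $P_n$ is the pro-$p$ completion of the pure braid group.

Write $F_3=\langle a,b,c\rangle$ and $F_2=G=\langle a,c\rangle$. For $n=3$ and $i=2$, the inverse of (2) is
$$P:G\to P_3,\qquad P(a)=x_{12},\quad P(c)=x_{23}.$$
Here $P(a)$ sends $(a,c)$ to $(b^{-1}ab,\,c)$, and $P(c)$ sends $(a,c)$ to $(a,\,c^{-1}b^{-1}cbc)$. With $N=\ker r_2\subset A_3$ we have $\ker\epsilon_2=P(G)\ltimes N$.

### The relative Magnus expansion

The kernel $K$ of $F_3\to G$ is the free pro-$p$ group on the profinite space of elements $b^g=gbg^{-1}$, $g\in G$. The substitution $b^g\mapsto1+t_g$ therefore gives an isomorphism
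$$E=(E_r)_r:\ \mathbb Z_p[[K]]\xrightarrow{\ \sim\ }\prod_{r\ge0}\mathcal M(G^r).$$
Here $t_{g_1}\cdots t_{g_r}$ is the Dirac mass at $(g_1,\dots,g_r)$. Put $t=t_1$.

Let $K_r$ consist of the $u\in K$ with $E_i(u)=0$ for $0<i<r$. Then $K_2=[K,K]$ and $E_1:K/K_2\cong\Lambda$. On the leading terms $E_r(u)$ of elements $u\in K_r$:

- conjugation by $g\in G$ acts by left translation by $g$;
- an element $\vartheta\in\ker\epsilon_2$ acts by right translation by $\lambda_2(\vartheta)^{-1}$.

For $r\ge2$, $u\in K_r$ and clopen $V\subset G$, we have
$$E_r(u)(V^r)=0.\tag{3}$$
Indeed, the homomorphism $K\to\mathbb Z_p$ given by $b^g\mapsto 1_V(g)$ kills $u$.

Define bijections of $G^r$ by
$$\rho(g)=(g_1^{-1}g_2,\dots,g_1^{-1}g_r,\ g_1^{-1}),\qquad S(g)=(g_1^{-1},\dots,g_r^{-1}).$$
The map $\rho$ rotates $(1,g_1,\dots,g_r)$, taken modulo left translation. Direct calculation gives
$$q:=\rho^{-1}S\rho S:\ g\longmapsto g_1\,g\,g_1^{-1}.\tag{4}$$

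For $H\in N$, the conjugators $u_a,u_b,u_c$ lie in $K$. Put $N_m=\{H\in N:u_b\in K_m\}$.

**Lemma 3.** *Let $H\in N_m$, $k=m+1$, $M=E_m(u_b)$ and $M'=E_k(u_b)$. Let $Z\subset G^k$ be a closed set, stable under left translation, that contains the support of $[t,M]$.*

1. *We have $u_a,u_c\in K_k$, and $E_k(u_a)$, $E_k(u_c)$ are supported on $Z$. In particular $\bigcap_mN_m=1$.*
2. *We have $\rho M=M$. If $m\ge2$, then $M'-\rho^{-1}M'$ is supported on $Z\cup\rho^{-1}Z$.*
3. *The map $H\mapsto M$ is a homomorphism on $N_m$. It transforms conjugation by $P(g)$ into simultaneous conjugation by $g$.*

*Proof.* Since $H$ fixes $abc$,
$$u_b^{-1}bu_b=v\,b\,v',\qquad v=u_a^{-1}a^{-1}u_aa,\quad v'=cu_c^{-1}c^{-1}u_c.\tag{5}$$
If $u_a,u_c\in K_j$, then for $j\le r<2j$ we have
$$E_r(v)=(a^{-1}-1)E_r(u_a),\qquad E_r(v')=(1-c)E_r(u_c).$$
Fox calculus shows that $(\xi,\xi')\mapsto(a^{-1}-1)\xi+(1-c)\xi'$ is injective on $\Lambda^2$. It is therefore injective for measures on any left-stable clopen subset of $G^r$, because such a set is a product of $G$ with a profinite space.

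For $j\le m$, the degree $j$ part of (5) now gives $E_j(u_a)=E_j(u_c)=0$. In degree $k$ it gives
$$[t,M]=E_k(v)+E_k(v').$$
Restricting to left-stable clopen sets disjoint from $Z$ proves part 1.

Push forward along $(y_0,\dots,y_r)\mapsto(y_0^{-1}y_1,\dots,y_0^{-1}y_r)$. This sends $t\xi$ to $\xi$ and $\xi t$ to $\rho\xi$, and it kills $(g-1)\xi$. Hence $M=\rho M$. For $m\ge2$, the degree $k+1$ part of (5) is
$$[t,M']=E_{k+1}(v)+E_{k+1}(v')+E_k(v)\,t+t\,E_k(v').$$
The same push-forward gives $M'-\rho M'=\rho E_k(v)+E_k(v')$. This proves part 2.

By part 1, $H$ acts trivially on $F_3/K_k$. So (1) shows that $H\mapsto M$ is additive. For $\vartheta=P(g)$ it also gives
$$u_b(\vartheta H\vartheta^{-1})\equiv u_b(\vartheta)\,\vartheta(u_b(H))\,u_b(\vartheta)^{-1}\pmod{K_k}.$$
The leading term on the right is $gMg^{-1}$. ∎

## 3. The defect of a special automorphism

For $\theta\in A_2$ put
$$\theta_L=\theta^{12,3}\theta^{1,2},\qquad\theta_R=\theta^{1,23}\theta^{2,3},\qquad\Theta=\theta_R\theta_L^{-1}.$$
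Each parenthesization of four letters gives a product of three commuting cablings of $\theta$. Passing from $((12)3)4$ to $1(2(34))$ in the two possible ways gives
$$\Theta^{1,2,34}\,\Theta^{12,3,4}=\Theta^{2,3,4}\,\Theta^{1,23,4}\,\Theta^{1,2,3}.\tag{6}$$
Every deletion sends both $\theta_L$ and $\theta_R$ to $\theta$. So we can write uniquely
$$\Theta=P(f)H,\qquad f\in G,\quad H\in N.$$
Taking longitudes in $\epsilon_1\Theta=\epsilon_3\Theta=1$ shows that $f\in[G,G]$. It follows that all three deletions kill both $P(f)$ and $H$.

The core of the paper is the following statement, proved in §§4–6.

**Theorem D.** *If $H\in N_2$, then $H=1$.*

## 4. Loops without self-intersection

Define $\eta:G\times G\to\Lambda$ by
$$\eta(h,g)=E_1\big(P(g)(h)\,h^{-1}\big)\,g .$$
The actions on $K/K_2$ described in §2 give
$$\eta(hh',g)=\eta(h,g)+h\,\eta(h',g),\qquad\eta(h,gg')=\eta(h,g)\,g'+\eta(h,g').$$
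The formulas for $P(a)$ and $P(c)$ give
$$\eta(a,a)=(a-1)a,\qquad\eta(c,c)=c-1,\qquad\eta(a,c)=\eta(c,a)=0.$$
Consequently $\eta(ca,ca)=(ca-1)a$.

By Fox calculus, $\eta$ extends to a continuous bilinear map on $\Lambda$ and on $\hat U$. It vanishes if either argument is constant, and it lowers degree by at most one. Its part of degree $-1$ is
$$\eta_0(w_1z,\,z'w_2)=\delta_{zz'}\,w_1zw_2\qquad(z,z'\in\{x,y\}).$$

Put $J_\ell=(\ell-1)\Lambda+\Lambda(\ell-1)$ and
$$\Sigma=\{\ell\in G:\ \eta(\ell,\ell)\in J_\ell\}.$$

**Proposition 4.** *The set $\Sigma$ is closed, contains $a,c,ca$, and is stable under conjugation and $\mathbb Z_p$-powers. Every $\ell\ne1$ in $\Sigma$ is conjugate in $G(\mathbb Q_p)$ to $w^s$, for some $w\in\{a,c,ca\}$ and $s\in\mathbb Z_p\setminus\{0\}$.*

*Proof.* Closedness follows from compactness of $\Lambda$. Let $L$ have no constant term, let $\upsilon$ be a power series in $L$, and let $\gamma$ be group-like. The product rules give
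$$\eta(\upsilon L,\upsilon L)=\upsilon\,\eta(L,L)\,\upsilon,\qquad
\eta(\gamma L\gamma^{-1},\gamma L\gamma^{-1})\in\gamma\big(\eta(L,L)+L\hat U+\hat UL\big)\gamma^{-1}.$$
The same formulas hold over $\Lambda$, and they prove the first assertion.

They also show that, for $1\ne\ell\in\Sigma$, the series $L=\log\ell$ satisfies
$$\eta(L,L)=Lu+u'L\quad\text{for some }u,u'\in\hat U.\tag{7}$$
Property (7) is preserved by scaling $L$ and by conjugating it in $G(\mathbb Q_p)$.

*Step 1: the leading term of $L$ is linear.* Let $l$ be the leading term, and suppose it has degree $n\ge2$. By the Poincaré–Birkhoff–Witt theorem, a nonzero Lie polynomial is not a product of two polynomials of positive degree.

The left side of (7) starts in degree at least $2n-1$. So the constant terms of $u,u'$ are opposite, and we may remove them. If the lowest remaining degree $e$ in $u,u'$ were less than $n-1$, we would have $lu_e=-u'_el$. This would make $u'_e$ a left factor of $l$. Hence, writing $u,u'$ now for the parts of degree $n-1$,
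$$\eta_0(l,l)=lu+u'l.$$
Write $l=A_xx+A_yy=xB_x+yB_y$. Since $l$ does not factor, each of the pairs $(A_x,A_y)$ and $(B_x,B_y)$ is linearly independent. Sorting words by their middle letter $z$ gives
$$A_z\otimes(B_z-u)=u'\otimes B_z\qquad(z=x,y).$$
Choosing $z$ with $A_z\notin\mathbb Q_pu'$ gives $u'=0$. Then $B_x=u=B_y$, a contradiction.

So $l=\alpha x+\beta y$. The linear part of (7) says that $\alpha^2x+\beta^2y$ is proportional to $l$, that is, $\alpha\beta(\alpha-\beta)=0$. Thus $l=s\bar w$, where $w\in\{a,c,ca\}$ and $\bar w$ is the linear part of $W=\log w$. Replace $L$ by $L/s$.

*Step 2: the higher terms can be conjugated away.* Suppose $L=W+l'+\cdots$, with $l'$ a Lie polynomial of degree $n\ge2$. The values of $\eta(w,w)$ above give $\eta(W,W)=Wv$, where $v$ has constant term $1$. The element $\eta(L,L)-Lv$ lies in $L\hat U+\hat UL$ and vanishes below degree $n$. Its part of degree $n$ is
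$$\eta_0(\bar w,l')+\eta_0(l',\bar w)-l'.$$
This part lies in $\bar w\hat U+\hat U\bar w$, because some automorphism of $\hat U$ tangent to the identity sends $L$ to $\bar w$.

For $w=a$ or $w=c$, the first two terms lie in that subspace. For $w=ca$, both equal $l'$. In every case $l'\in\bar w\hat U+\hat U\bar w$.

It follows that $l'=[\bar w,l'']$ for a Lie polynomial $l''$ (compare [S1]). To see this, change variables so that $\bar w=x$. Encode $x^{i_0}y\cdots yx^{i_r}$ by the monomial $z_0^{i_0}\cdots z_r^{i_r}$. Lie polynomials of degree $r$ in $y$ correspond to the polynomials in the differences $z_{i-1}-z_i$ that are fixed by the Dynkin idempotent. Our polynomial vanishes at $z_0=z_r=0$, and hence along $z_0=z_r$. So it is divisible by $z_0-z_r$. This factor is symmetric in the differences, so the quotient is again Lie.

Conjugation by $\exp l''$ removes $l'$. The process converges and conjugates $L$ to $W$. ∎

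## 5. Reading a braid along two strands

Let $\mathcal K=P_4\cap\ker\epsilon_2\cap\ker\epsilon_3$. For $i=2,3$, let $\sigma_i:F_3\to P_4\cap\ker\epsilon_i$ be the inverse of $\lambda_i$. By (2),
$$\epsilon_2\sigma_3(u)=\epsilon_3\sigma_2(u)=P(u|_{b=1}).$$
So both $\lambda_2$ and $\lambda_3$ identify $\mathcal K$ with $K$, and both send $x_{23}$ to $b$.

Let $\varsigma$ be the automorphism $b^g\mapsto b^{g^{-1}}$ of $K$. It acts on Magnus expansions by $S$. Put $\omega=\varsigma\lambda_2\lambda_3^{-1}\in\operatorname{Aut}K$.

**Lemma 5.** *There is a continuous map $\mu:G\to\Lambda$ with $\mu(1)=0$ such that $\omega$ acts on Magnus expansions by*
$$t_g\longmapsto t_g+[\mu(g),t_g]+(\text{degree}\ge3).\tag{8}$$
*For $\ell\in G$ and $n\in\mathbb Z_p$,*
$$\mu(\ell^n)\equiv n\,\mu(\ell)+\tbinom n2\,\eta(\ell,\ell)\pmod{J_\ell}.\tag{9}$$

*Proof.* The braid $D(g)=P(g)^{1,23,4}$ commutes with $x_{23}$. The braid $\kappa(g)=\sigma_3(g)D(g)^{-1}\sigma_2(g)$ lies in $\mathcal K$, and
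$$\sigma_3(g)\,x_{23}\,\sigma_3(g)^{-1}=\kappa(g)\,\sigma_2(g)^{-1}x_{23}\,\sigma_2(g)\,\kappa(g)^{-1}.$$
Apply $\varsigma\lambda_2$. We find that $\omega(b^g)$ is the conjugate of $b^g$ by $\omega(\lambda_3\kappa(g))$. In particular $\omega$ is trivial on $K/K_2$, and (8) holds with $\mu(g)=E_1(\lambda_3\kappa(g))$.

Identify $\mathcal K^{\rm ab}$ with $\Lambda$ through $E_1\lambda_3$, and put $X=\sigma_2(\ell)$, $Y=\sigma_3(\ell)$. We have $r_3(Y)=(\ell,1)$ and $r_3(X)=(z,P(\ell))$ with $z\in K$. So $Y$ acts on $\Lambda$ by left multiplication by $\ell$, and $X$ acts by right multiplication by $\ell^{-1}$. We may therefore calculate in the quotient of $\langle\mathcal K,X,Y\rangle$ in which $\mathcal K$ becomes the central subgroup $\Lambda/J_\ell$.

The commutator $XYX^{-1}Y^{-1}$ has longitude $z\,P(\ell)(\ell)\,z^{-1}\ell^{-1}$, so its class is $\eta(\ell,\ell)$. Also $D(\ell)^{-1}=Y^{-1}\kappa(\ell)X^{-1}$. For positive integers $n$, in this quotient,
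$$\kappa(\ell^n)=\kappa(\ell)^n\,Y^n(Y^{-1}X^{-1})^nX^n=\kappa(\ell)^n\,(XYX^{-1}Y^{-1})^{\binom n2}.$$
Continuity gives (9) for all $n\in\mathbb Z_p$. ∎

## 6. Proof of Theorem D

Suppose $H\ne1$. By Lemma 3 there is $m\ge2$ with $H\in N_m$ and $M=E_m(u_b)\ne0$. Put $k=m+1$ and $M'=E_k(u_b)$. We show in four steps that $M=0$.

### Step 1. Two equations

Let $Z\subset G^k$ be closed and stable under left and right translation. Assume it contains $\langle a\rangle^k$, $\langle c\rangle^k$ and the support of $[t,M]$. Put
$$K^Z=\{z\in K_k:\ \operatorname{supp}E_k(z)\subset Z\}.$$
This is a normal subgroup of $F_3$, stable under $\ker\epsilon_2$. By Lemma 3 it contains $u_a$, $u_c$, $u_a|_{a=1}$ and $u_c|_{c=1}$. Since $H$ fixes $abc$, it acts trivially on $F_3/K^Z$.

Write $f$ for $P(f)$ in cablings. Equation (6) becomes
$$H^{1,23,4}=(f^{1,23,4})^{-1}(\Theta^{2,3,4})^{-1}\,\Theta^{1,2,34}\,\Theta^{12,3,4}\,(\Theta^{1,2,3})^{-1}.\tag{10}$$
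Let $\Pi\in P_4$ be the right side with each $\Theta$ replaced by $f$. Deleting strand 2 or strand 3 shows that $\Pi\in\mathcal K$. The cablings of $H$ have the following images.

| | $H^{2,3,4}$ | $H^{12,3,4}$ | $H^{1,23,4}$ | $H^{1,2,34}$ | $H^{1,2,3}$ |
|---|---|---|---|---|---|
| $r_2$ | $(u_a\vert_{a=1},1)$ | $(u_a,H)$ | $(u_b,H)$ | $(1,1)$ | $(1,1)$ |
| $r_3$ | $(1,1)$ | $(1,1)$ | $(u_b,H)$ | $(u_c,H)$ | $(u_c\vert_{c=1},1)$ |

Apply $r_2$ and $r_3$ to (10). All factors land in $F_3\rtimes\ker\epsilon_2$, so we can pass to $(F_3/K^Z)\rtimes\operatorname{Aut}(F_3/K^Z)$. There every column except the middle one becomes trivial. Hence
$$\lambda_2\Pi\equiv u_b\equiv\lambda_3\Pi\pmod{K^Z}.$$
Now expand $\varsigma(\lambda_2\Pi)=\omega(\lambda_3\Pi)$ using (8). Degrees $m$ and $k$ give
$$SM=M,\qquad \operatorname{supp}(SM'-M'-T)\subset Z.\tag{11}$$
Here $T=T_0+\dots+T_m$, with
$$T_j=\int t_{g_1}\cdots t_{g_j}\;\nu_j(g)\;t_{g_{j+1}}\cdots t_{g_m}\,dM(g),\qquad\nu_j(g)=\mu(g_{j+1})-\mu(g_j),$$
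and $g_0=g_{m+1}=1$.

### Step 2. The support consists of commuting tuples

First take $Z=G^k$. By Lemma 3, (11) and (4), the measure $M$ is invariant under $g\mapsto g_1gg_1^{-1}$. This map generates a $\mathbb Z_p$-action. The action is free on the open set where $g_1$ fails to commute with some entry.

By Lemma 1, $g_1$ commutes with all entries of $g$ for every $g\in\operatorname{supp}M$. The same applies to $\rho^ig$, whose first entry is $g_i^{-1}g_{i+1}$ and whose entries generate the same subgroup. So all entries of $g$ commute.

For $(y_1,\dots,y_k)\in G^k$ put $y_0=1$. For $0\le i\le k$, let $Z_i$ be the closed set on which the points $y_r$ with $r\ne i$ lie in one coset of an abelian subgroup. Then $SZ_i=Z_i$ and $\rho^{-1}Z_i=Z_{i+1}$, with indices modulo $k+1$.

We may now take $Z=Z_0$ in Step 1. Moreover, $T_j$ is supported on $Z_{j+1}$.

### Step 3. The entries lie in $\Sigma$

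Let $\psi$ be a $q$-invariant continuous function on $G^k$ that vanishes on $Z_0\cup Z_1$. By Lemma 3, $M'-\rho^{-1}M'$ is supported on $Z_0\cup Z_1$. So is its image under $S$, which is $SM'-q^{-1}\rho^{-1}SM'$. Therefore $\psi$ has integral zero against both $(1-\rho^{-1})M'$ and $(1-\rho^{-1})SM'$. By (11),
$$\int\psi\;d(T-\rho^{-1}T)=0.\tag{12}$$
The unknown $M'$ has now been eliminated.

Call $g\in G^m$ *exceptional* if some value occurs at least $m$ times in $(1,g_1,\dots,g_m)$. This property is preserved by $\rho$.

Let $g\in\operatorname{supp}M$ be non-exceptional. Its entries lie in a maximal procyclic subgroup $C=\langle\ell\rangle$. We claim that $\ell\in\Sigma$.

After applying a power of $\rho$, we may assume $g_1\ne1$. Choose $1\le j\le m$ with $g_j\ne g_{j+1}$, and write $g_i=\ell^{n_i}$. Let $Y\subset G\setminus C$ be clopen and stable under left and right multiplication by $C$. For $h\in G^m$ put
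$$i(h,y)=(h_1,\dots,h_j,\,y,\,h_{j+1},\dots,h_m).$$

If $y\in Y$, then $i(g,y)$ lies in no $Z_r$ with $r\ne j+1$. Indeed, after removing one of $1,g_1,\dots,g_m$, two distinct elements of $C$ remain. A coset of an abelian subgroup through both is contained in $C$, whereas $y\notin C$.

By compactness there is an open normal subgroup $V\subset G$ such that $VY=Y$ and $i(gV^m\times Y)$ avoids all these $Z_r$. Let $g'\in gV^m\cap\operatorname{supp}M$, and let $V'\subset V$ be open and normal in $G$. The entries of $g'$ commute, and $Y$ is bi-invariant under $CV$. So the indicator function $\psi$ of $i(g'V'^m\times Y)$ is $q$-invariant.

For this $\psi$, only $T_j$ and $\rho^{-1}T_{j-1}$ contribute to (12). Using $\rho M=M$, we get
$$\int_{g'V'^m}\delta(h)(Y)\,dM(h)=0,\qquad\text{where }\ \delta(h)=\nu_j(h)-h_1\,\nu_{j-1}(\rho h).$$
Thus the product of $M$ with the continuous function $h\mapsto\delta(h)(Y)$ vanishes near $g$. Since $g\in\operatorname{supp}M$, this forces $\delta(g)(Y)=0$.

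On the other hand, (9) gives, modulo $J_\ell$,
$$\delta(g)\equiv\left[\tbinom{n_{j+1}}2-\tbinom{n_j}2-\tbinom{n_{j+1}-n_1}2+\tbinom{n_j-n_1}2\right]\eta(\ell,\ell)=n_1(n_{j+1}-n_j)\,\eta(\ell,\ell).$$
The scalar is nonzero, so $\eta(\ell,\ell)(Y)=0$ for every such $Y$. The total mass of $\eta(\ell,\ell)$ is also zero. Hence its image in $\Lambda/J_\ell=\mathcal M(C\backslash G/C)$ vanishes. This proves the claim.

Let $X\subset G^m$ be the set of commuting tuples with all entries in $\Sigma$. It is closed and stable under conjugation. We have shown that every point of $\operatorname{supp}M$ outside $X$ is exceptional.

If there were such a point, applying a power of $\rho$ would give $(h,\dots,h)\in\operatorname{supp}M$ with $h\notin\Sigma$. Choose a clopen neighbourhood $V$ of $h$ disjoint from $\Sigma$. Since $1\notin V$, the exceptional tuples in $V^m$ are diagonal. So $M|_{V^m}$ is supported on the diagonal, and it vanishes by (3). This is a contradiction. Therefore
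$$\operatorname{supp}M\subset X.$$

### Step 4. Boundary loops

We bring in the third boundary component. Let $\pi$ be the automorphism $(a,b,c)\mapsto(a,c,c^{-1}bc)$. It normalizes $A_3$. We have the lantern relation
$$\pi\,\tau^{12,3}\,\pi^{-1}=P(ca),$$
since both sides fix $abc$ and conjugate $a$ and $c$ by $c^{-1}bc$.

Put $\theta_D=\pi\theta_L\pi^{-1}$. As $\tau$ is central in $A_2$, the automorphisms $\theta_L$, $\theta_R$, $\theta_D$ commute with $P(a)$, $P(c)$, $P(ca)$ respectively. Also $\epsilon_2\theta_D=\epsilon_3\theta_D=\theta$. As in §3, we can therefore write
$$\theta_D\theta_L^{-1}=P(f^\dagger)H^\dagger,\qquad H^\dagger\in N,\quad\epsilon_3H^\dagger=1.$$
Put $c'=f^{-1}cf$ and $d=(f^\dagger)^{-1}ca\,f^\dagger$. These two elements form a basis of $G$. Conjugating $P(c)P(a)=P(ca)$ by $\theta_L$ gives
$$H^{-1}P(c')H\,P(a)=(H^\dagger)^{-1}P(d)H^\dagger.$$
Hence $c'a=d$, and
$$H^{-1}\cdot P(c')HP(c')^{-1}=(H^\dagger)^{-1}\cdot P(d)H^\dagger P(d)^{-1}.\tag{13}$$

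We claim that $H^\dagger\in N_m$. Suppose $H^\dagger\in N_j$ with $j<m$. By (13) and Lemma 3, its measure on $G^j$ is invariant under conjugation by $d$. By Lemma 1 this measure is supported on $\langle d\rangle^j$. The map $c\mapsto1$ is injective on $\langle d\rangle$, and $\epsilon_3H^\dagger=1$. So the measure is zero, and the claim follows by induction.

Let $M^\dagger$ be the measure of $H^\dagger$ on $G^m$. For the conjugation action, (13) gives
$$(c'-1)M=(d-1)M^\dagger.\tag{14}$$
The restriction of $M^\dagger$ to the complement of $X$ is $d$-invariant, and $\langle d\rangle^m\subset X$. The proof of Lemma 1 shows that $M^\dagger$ is also supported on $X$.

By Proposition 4, every $g\in X$ other than $(1,\dots,1)$ has the form
$$g_i=\gamma\,w^{s_i}\gamma^{-1},\qquad w\in\{a,c',d\},\quad s\in\mathbb Z_p^m\setminus\{0\},\quad\gamma\in G(\mathbb Q_p).$$
The abelianization of $g$ determines $w$ and $s$. This divides $X\setminus\{(1,\dots,1)\}$ into three sets $X_w$, each open in $X$. By Lemma 2, the class $\Xi(g)$ of $\gamma$ in $\hat U/\hat U(w-1)$ is a continuous $G$-equivariant function on $X_w$.

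For a continuous compactly supported function $\chi$ on $\mathbb Z_p^m\setminus\{0\}$, put
$$\xi_w(\chi)=\int_{X_w}\chi(s)\,\Xi\;dM,$$
and define $\xi_w^\dagger(\chi)$ in the same way using $M^\dagger$. By (14), lifts $\xi,\xi^\dagger\in\hat U$ of these classes satisfy
$$(c'-1)\xi-(d-1)\xi^\dagger=v(w-1)\quad\text{for some }v\in\hat U.$$
Compare components in $\hat U=\mathbb Q_p\oplus(c'-1)\hat U\oplus(d-1)\hat U$, using $a-1=-(c'-1)a+(d-1)$. If $v_0$ is the constant term of $v$, we find that $\xi_w(\chi)$ equals $-v_0$, $v_0$, $0$ for $w=a,c',d$ respectively.

So $\xi_w(\chi)$ is a scalar. It equals its augmentation $\int_{X_w}\chi\,dM$, and it vanishes for $w=d$. The equations $\epsilon_3H=\epsilon_1H=1$ give
$$\int_{X_a}\chi\,dM+\int_{X_d}\chi\,dM=0=\int_{X_{c'}}\chi\,dM+\int_{X_d}\chi\,dM.$$
Therefore $\xi_w(\chi)=0$ for all $w$ and all $\chi$.

Let $\hat U$ act on $\hat U^{\hat\otimes m}$ by the diagonal adjoint action, and put $W=\log w$. On $X_w$,
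$$g_1\otimes\dots\otimes g_m=\sum_{n\in\mathbb N^m}\frac{s^n}{n!}\;\Xi(g)\cdot\big(W^{n_1}\otimes\dots\otimes W^{n_m}\big).$$
Integrate over the part of $X_w$ where $s$ lies in a given compact open subset of $\mathbb Z_p^m\setminus\{0\}$. The result is zero. Since $\mathcal M(G^m)$ embeds in $\hat U^{\hat\otimes m}$, the measure $M$ vanishes on that part.

So $M$ is supported at $(1,\dots,1)$. Its total mass is zero by (3). Hence $M=0$, and Theorem D is proved. ∎

## 7. Proofs of Theorems A, B and C

### Facts from [AET, §§1–2]

Let $X_1,\dots,X_n$ be free Lie generators. A tangential derivation $X_i\mapsto[v_i,X_i]$ has divergence
$$j=\Big\langle\sum_iX_i\,\partial_iv_i\Big\rangle.$$
Here $v=\sum_iX_i\partial_iv$, the series $v_i$ has no linear term in $X_i$, and $\langle\cdot\rangle$ denotes the class modulo commutators.

The divergence integrates to a group cocycle $J$, with $J(e^v)=\frac{e^v-1}{v}\cdot j(v)$. With $X_i=\log x_i$, the cocycle $J$ commutes with cabling and vanishes on the prounipotent pure braid group.

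The group $\mathrm{KV}(\mathbb Q_p)$ consists of the automorphisms $\theta$ of $G(\mathbb Q_p)$ that fix $ac$, send $a$ and $c$ to conjugates of themselves, and satisfy
$$J(\theta)=\langle\sigma(\log ac)-\sigma(\log a)-\sigma(\log c)\rangle$$
for some power series $\sigma$. The group $\mathrm{KRV}$ is defined in the same way with $x+y$ in place of $\log ac$.

By the hexagon equations, $\alpha_f$ agrees with $\mathrm{aut}_f$ up to an inner automorphism. Likewise the Kashiwara–Vergne solution attached to $\Phi$ agrees with $\mathrm{aut}_\Phi$ up to an inner automorphism. So, modulo inner automorphisms, conjugation by $\mathrm{aut}_\Phi$ identifies $\mathrm{KV}$ with $\mathrm{KRV}$ and $\mathrm{GT}_1$ with $\mathrm{GRT}_1$.

### Proof of Theorem A

Let $\theta\in\mathrm{KV}_p$. By Lemma 2, $\theta\in A_2$. The cocycle and cabling rules give
$$J(\theta_L)=J(\theta_R)=\langle\sigma(\log abc)-\sigma(\log a)-\sigma(\log b)-\sigma(\log c)\rangle.$$
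This class is fixed by $A_3$. Hence $J(\Theta)=0$, so $J(H)=0$ and $j(\log H)=0$.

By Lemma 3, the components $v_1,v_3$ of $\log H$ have degree at least two in $X_2=\log b$. The part of $v_2$ linear in $X_2$ is $-\int gX_2g^{-1}\,dE_1(u_b)(g)$. So the part of $j(\log H)$ linear in $X_2$ is
$$-\langle X_2\cdot SE_1(u_b)\rangle.$$
A cyclic word with a single $X_2$ determines the word that follows this letter. Therefore $E_1(u_b)=0$, that is, $H\in N_2$. By Theorem D, $\Theta=P(f)$.

Equation (6) is now Drinfeld's pentagon equation for $f$. Moreover, conjugation by $\theta_L$ fixes $P(a)$ and sends $P(c)$ to $P(f^{-1}cf)$. Applying $r_2$ shows that, up to an inner automorphism of $G$, $\theta$ is given by
$$a\mapsto a,\qquad c\mapsto f^{-1}cf.$$

In particular $f^{-1}cfa$ is conjugate to $ca$. Let $c_2$ be the coefficient of $xy$ in $f$. Comparing terms of degree three gives $c_2[y,[x,y]]\in\mathbb Q_p\,[x+y,[x,y]]$, so $c_2=0$.

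Furusho [F1] proved that a commutator solution of the pentagon equation satisfies the remaining equations of $\mathrm{GT}$, with $\lambda=\pm\sqrt{1+24c_2}$. Hence $f\in\mathrm{GT}_{p,1}$. The automorphism $\theta\alpha_f^{-1}$ is inner and fixes $ac$, so it equals $\tau^n$ for some $n\in\mathbb Z_p$.

Finally, the outer class of $\mathrm{aut}_f$ determines the double coset $\langle c\rangle f\langle a\rangle$. This determines $f\in[G,G]$, and then $n$. ∎

### Proof of Theorem B

The inclusion $\mathrm{DMR}_0\hookrightarrow\mathrm{KRV}$ is usually written with $z=-x-y$ as one of the two generators. We first check that, modulo inner derivations, the choice of two among $x,y,z$ does not matter.

Let $D$ send $x\mapsto[u,x]$, $y\mapsto[v,y]$ and $z\mapsto0$, with $u,v$ Lie series of degree at least two. In the basis $(x,z)$, the derivation $D-\operatorname{ad}v$ has divergence
$$\langle x\partial_xu-x\partial_xv-x\partial_yu-y\partial_yv\rangle.$$
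Applying $\partial_y$ to $[u,x]+[v,y]=0$ gives $\langle x\partial_yu+y\partial_yv\rangle=\langle v\rangle=0$. Also $\langle x\partial_xv+y\partial_yv\rangle=\langle v\rangle=0$. So the displayed divergence equals $j(D)$, as required.

Now let $(\lambda,f)\in\mathrm{DMR}_p$. The Galois action and the cyclotomic character show that $\mathrm{GT}_p\to\mathbb Z_p^\times$ is onto. So we may assume $\lambda=1$. By the bitorsor theorem of [EF1], we then have $f\in[G,G]$ and $\phi_f\in\mathrm{DMR}_0(\mathbb Q_p)$.

By [S2, EF2] and the calculation above, $\mathrm{aut}_{\phi_f}$ lies in $\mathrm{KRV}$ modulo inner automorphisms. So $\mathrm{aut}_f$ lies in $\mathrm{KV}(\mathbb Q_p)$ modulo inner automorphisms of $G(\mathbb Q_p)$.

By Lemma 2, $\mathrm{aut}_f(ac)$ is conjugate to $ac$ already in $G$. Composing $\mathrm{aut}_f$ with an inner automorphism of $G$ therefore gives some $\theta\in A_2$. It differs from an element of $\mathrm{KV}(\mathbb Q_p)$ by a power of $\tau$, so $\theta\in\mathrm{KV}_p$.

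By Theorem A, $\mathrm{aut}_f$ has the same outer class as $\mathrm{aut}_{f'}$ for some $f'\in\mathrm{GT}_{p,1}$. Hence $f=f'$. ∎

### Proof of Theorem C

The last three paragraphs used only that $\mathrm{aut}_{\phi_f}$ satisfies the Kashiwara–Vergne equations. By [KM], this holds whenever $I_1$ vanishes at $\phi_f$. So the zero sets of $I_1$ and of $I_{\rm DS}$ in $[G,G]$ are both equal to $\mathrm{GT}_{p,1}$.

The algebra $\mathcal O$ separates points of $[G,G]$. By the $p$-adic Stone–Weierstrass theorem [Ka], it is dense in the algebra of continuous $\mathbb Q_p$-valued functions. The closure of either ideal in that algebra is therefore a closed ideal, and so consists of all functions vanishing on its zero set. Thus both ideals have the same closure in $\mathcal O$, namely
$$\{w\in\mathcal O:\ w(\phi_f)=0\ \text{ for all }f\in\mathrm{GT}_{p,1}\}.$$

By [B, O, W, H], $I_{\rm mot}$ is the ideal of $\mathrm{GRT}_1$. It is therefore contained in this closure.

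For the reverse inclusion it suffices that $\mathrm{GT}_{p,1}$ is Zariski dense in $\mathrm{GT}_1$. By results of Soulé and Ihara, the graded Lie algebra of the Galois image contains an element with nonzero depth-one term in every odd weight at least three (see [HM]). By the Deligne–Drinfeld theorem these elements generate $\mathfrak{grt}_1$. ∎
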